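# The Point Explosion Problem for Inviscid Gases with Nonlinear Heat Conduction: Existence and Uniqueness of the Thermal Wave in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the three-dimensional compressible Euler equations with heat conductivity $\kappa(\rho)\theta^n$, $n>11/6$, we construct the solution produced by an instantaneous release of energy at one point of a cold gas at rest. The ambient density is any smooth positive function, and no symmetry is assumed. The solution has a sharp thermal front, is asymptotic as $t\to0$ to the Zel'dovich–Kompaneets solution of the nonlinear heat equation, and is unique for small times in a class defined by first-order bounds. We also obtain pointwise asymptotics of the density, velocity and temperature, and the first correction to the position of the front. In a uniform gas, the solution exists until the Mach number of the front falls to a fixed constant.

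## 1 Introduction

In the first moments of a very intense explosion, energy is carried mainly by radiation or by electrons, and the heat conductivity grows like a high power of the temperature (cf. [24, Chapter X], [3, 10]). The standard model is

$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho u)=0,\\
&(\rho u)_t+\operatorname{div}(\rho u\otimes u)+(\gamma-1)\nabla(\rho\theta)=0,\\
&\big(\rho(\theta+\tfrac12|u|^2)\big)_t+\operatorname{div}\big(\rho u(\gamma\theta+\tfrac12|u|^2)\big)=\operatorname{div}\big(\kappa(\rho)\theta^n\nabla\theta\big)
\end{aligned}\tag{1.1}
$$

for $x\in\mathbb R^3$, $t>0$. Here $\rho$, $u$ and $\theta$ are the density, velocity and temperature, the specific heat is one, $\gamma>1$, and $\kappa$ is smooth and positive on $(0,\infty)$. The usual exponents are $n=5/2$ for electron conduction, $n=3$ for radiation with constant opacity, and $n=13/2$ for Kramers' opacity. The *point explosion problem* is (1.1) with the data

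$$
\rho=\rho_0(x),\qquad \rho u=0,\qquad \rho(\theta+\tfrac12|u|^2)=E\,\boldsymbol\delta_{x=0}\qquad\text{at }t=0, \tag{1.2}
$$

where $E>0$ and $\rho_0$ is smooth and positive.

Put $\rho_*=\rho_0(0)$ and $\kappa_*=\kappa(\rho_*)$. If the motion of the gas and the variation of its density are ignored, (1.1) becomes $\rho_*\theta_t=\kappa_*\operatorname{div}(\theta^n\nabla\theta)$. The source solution of this equation, due to Zel'dovich and Kompaneets [23] and Barenblatt [2], is

$$
\bar\theta=\theta_c(t)\,\sigma\big(x/\ell(t)\big)_+^{\alpha},\qquad \sigma(y)=\tfrac12(1-|y|^2),\qquad \alpha=1/n. \tag{1.3}
$$

With $B$ the unit ball, the radius $\ell$ and the amplitude $\theta_c$ are determined by

$$
\rho_*\theta_c\ell^3\int_B\sigma^\alpha dy=E,\qquad \rho_*\ell\dot\ell=\alpha\kappa_*\theta_c^n,\qquad \ell(0)=0. \tag{1.4}
$$

Thus $\ell$ is a multiple of $t^{1/(3n+2)}$. Up to a constant, the ratio of the sound speed at the center to the speed of the front is

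$$
\delta:=\sqrt{(\gamma-1)\theta_c}\,\big/\,\dot\ell=\mathrm{const}\cdot\ell^{\,\omega},\qquad \omega:=3n-\tfrac12 .
$$

It tends to zero with $t$. One therefore expects the explosion to begin as the thermal wave (1.3), with a small velocity whose formal first approximation is

$$
\bar u(t,x)=-(\gamma-1)\int_0^t\nabla\bar\theta(s,x)\,ds. \tag{1.5}
$$

This picture is classical. To our knowledge, however, it has not been proved that (1.1)–(1.2) has such a solution, even for constant $\rho_0$. In a uniform gas the problem is self-similar only for $n=1/6$. For the physical exponents, Reinicke and Meyer-ter-Vehn [18] reduced it to ordinary differential equations by taking $\rho_0$ to be a particular singular power of $|x|$. The motion during the initial stage has been studied in the mechanics literature (cf. [10, 21]), and the uniform case has been computed numerically [20]. Source solutions in power-law media without gas motion are discussed in [11].

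In the present work we prove this picture for all $n>11/6$, a range containing the three exponents above, and for arbitrary $\gamma$, $\kappa$, $\rho_0$ and $E$. We do not treat $n\le 11/6$ or the later stage in which a shock forms. Uniqueness is proved within a class of thermal waves. Some restriction is natural, since weak solutions of the inviscid heat-conducting system are not unique even for smooth data with positive temperature [4].

Three difficulties arise. First, the conductivity and the sound speed both vanish on an unknown front, so the theory of hyperbolic–parabolic systems [22] does not apply. The velocity vanishes there like the power $1/n$ of the distance, and hence is not Lipschitz at any time. Second, the temperature equation contains derivatives of $\rho$ and $u$, while the equations for $\rho$ and $u$ on a fixed domain contain the speed of the front. This coupling must be closed without losing a derivative. Third, $\bar u$ in general contains a term $|x|^{3n-3}x$, which limits the regularity available at the center.

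We flatten the front by an averaged change of variables and use the single spatial weight $\sigma^{\alpha/2-1}$ for all unknowns. This weight is more singular than the one which makes the linearized heat operator symmetric. It makes the acoustic system strictly positive, and the heat operator still gains a full derivative in it. We use five derivatives, which the center allows when $5<\omega$, that is, $n>11/6$.

Several ingredients come from earlier work. Regularity of the front for the scalar equation is due to Daskalopoulos and Hamilton [6] and Koch [9]. Our change of variables is a smoothed version of that of Angenent [1] and Koch (see also [8, 19]), and smoothing diffeomorphisms are familiar from water waves [12]. Estimating tangential derivatives first and recovering normal ones by weighted elliptic estimates is a technique from physical vacuum problems [5]. It was combined with time weights around the Barenblatt profile by Luo and Zeng [14] and Zeng [25]. We also use Friedrichs' positivity method [7] and conormal spaces as in [15].

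## 2 Reformulation of the problem and main results

### 2.1 Similarity variables and the fixed domain

Set

$$
\tau=\log\ell,\quad z=x/\ell,\quad \rho=\rho_*e^{\lambda},\quad u=\dot\ell\,v,\quad \theta=\theta_cP^\alpha,\quad k=k(\lambda)=\kappa(\rho_*e^\lambda)/\kappa_* .
$$

The initial time becomes $\tau=-\infty$, and $\delta$ is a multiple of $e^{\omega\tau}$. Write $\mathcal D=\partial_\tau+(v-z)\cdot\nabla_z$. By (1.4), in the region $\{P>0\}$ system (1.1) reads

$$
\begin{aligned}
&\mathcal D\lambda+\operatorname{div}_zv=0,\\
&\mathcal Dv-(3n+1)v+\delta^2(\nabla_zP^\alpha+P^\alpha\nabla_z\lambda)=0,\\
&\alpha\mathcal DP-3P+(\gamma-1)P\operatorname{div}_zv=e^{-\lambda}\big(P\operatorname{div}_z(k\nabla_zP)+\alpha k|\nabla_zP|^2\big).
\end{aligned}\tag{2.1}
$$

Fix a radial function $\phi\ge0$ in $C_c^\infty(\{|y'|<1/2\})$ with integral one, and define

$$
Jf(y)=\int\phi(y')f\big(y+\sigma(y)y'\big)\,dy',\qquad y\in\bar B.
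$$

One unknown $w(\tau,y)$ will describe both the front and the temperature. We split it as

$$
w=\psi+\sigma g,\qquad \psi=Jw,\qquad X=X(w):=(\psi,\psi_\tau,\nabla\psi,g,\sigma\nabla g),
$$

and put

$$
z=\Phi(\tau,y)=e^{\psi}y,\qquad P(\tau,\Phi)=e^{2\psi}\sigma(y)(1+g). \tag{2.2}
$$

From now on $\sigma=\sigma(y)$, $r=|y|$, and derivatives without a subscript refer to the variables $(\tau,y)$. Then $\nabla_z=M\nabla$ and $\mathcal D=\partial_\tau+b\cdot\nabla$, where

$$
M=e^{-\psi}\Big(I-\frac{\nabla\psi\otimes y}{1+y\cdot\nabla\psi}\Big),\qquad b=M^Tv-\frac{1+\psi_\tau}{1+y\cdot\nabla\psi}\,y .
$$

### 2.2 Ansatz

Let $a=\alpha/2$ and $\lambda_0=\log(\rho_0/\rho_*)$. We introduce $V=(V_0,V')\in\mathbb R\times\mathbb R^3$ by

$$
\lambda=\lambda_0(e^\tau\Phi)+\sigma^aV_0,\qquad v=\delta\sigma^\alpha V',\qquad Y:=(\lambda,v). \tag{2.3}
$$

Write $\vartheta=e^{2\alpha\psi}(1+g)^\alpha$ and $\Lambda=e^\tau(\nabla\lambda_0)(e^\tau\Phi)$. Multiplying the first two equations of (2.1) by $\sigma^{1-a}$ and $\sigma^{1-\alpha}/\delta$ gives

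$$
\begin{aligned}
&\sigma\mathcal DV_0-a(b\cdot y)V_0+\delta\sigma^a\big(\sigma\operatorname{div}_zV'+(\sigma\Lambda-\alpha My)\cdot V'\big)=0,\\
&\sigma\mathcal DV'-\big(\tfrac32\sigma+\alpha\,b\cdot y\big)V'+\delta\sigma^a\vartheta\big(\sigma\nabla_zV_0-aV_0My\big)=\delta\big(\alpha\vartheta My-\sigma\nabla_z\vartheta-\sigma\vartheta\Lambda\big).
\end{aligned}
$$

We abbreviate this system as

$$
LV:=L_0V+\Pi V=H, \tag{2.4}
$$

where

$$
L_0=\sigma(\partial_\tau-y\cdot\nabla)+K,\qquad K=\operatorname{diag}\big(ar^2,\ (\alpha r^2-\tfrac32\sigma)I_3\big),\qquad \Pi=\sum_{j=1}^3A_j\sigma\partial_j+A_0 .
$$

The matrices $A_0,\dots,A_3$ are smooth functions of $y$ and of $(X,v,e^\tau,\delta\sigma^a)$, and vanish when the latter arguments vanish. With $S=\operatorname{diag}(\vartheta,I_3)$, the matrices $SA_1,SA_2,SA_3$ are symmetric. Also $H/\delta-(0,\alpha y)$ is a smooth function of $(y,X,e^\tau)$ which vanishes when $X$ and $e^\tau$ do.

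The third equation of (2.1) takes the form

$$
\mathcal Pw:=\alpha w_\tau-\sigma\Delta w+\alpha\,y\cdot\nabla w=h, \tag{2.5}
$$

$$
h=f+\sigma\operatorname{div}F+\sum_{j=1}^3m_j\cdot\sigma\partial_jG. \tag{2.6}
$$

Here $f,F,m_j,G$ are smooth functions of $(y,X,Y)$ for $y\in\bar B$ and small $(X,Y)$. They satisfy

$$
\begin{gathered}
f,\ F,\ m_j,\ G,\ \partial_Xf,\ \partial_XF\ \text{ vanish at }(X,Y)=0,\\
m_j\ \text{ depends only on }(y,\psi,\nabla\psi,g,\lambda).
\end{gathered}\tag{2.7}
$$

These facts are verified in the Appendix.

### 2.3 Main results

Let $O_1,O_2,O_3$ be the components of $y\times\nabla$. We write $\bar\partial$ for any of $\partial_\tau,O_i$, and $Z$ for any of $\partial_\tau,O_i,\sigma\partial_j$. Products of $|I|$ such fields are denoted by $\bar\partial^I$ and $Z^I$. On $Q_T=(-\infty,T)\times B$, set

$$
\|f\|_{j,\nu}^2=\sum_{|I|\le j}\int_{Q_T}e^{2\nu(T-\tau)}\sigma^{a-1}|Z^If|^2\,dy\,d\tau,\qquad |f|_{j,\nu}=\sum_{|I|\le j}\sup_{Q_T}e^{\nu(T-\tau)}|Z^If| .
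$$

Since $n>11/6$, we can fix $\mu\in(5,\omega)$. The higher-order norms are

$$
[f]=\|f\|_{5,1/2}+|f|_{1,1/2},\qquad \langle V\rangle=\|V\|_{5,\mu}+|V|_{0,\mu}+|\sigma\nabla V|_{0,\mu}.
$$

**Theorem 2.1.** *Let $n>11/6$. There are $\delta_*,C>0$, depending only on $n,\gamma,k,\lambda_0$, with the following property. If $e^{T_*}+\delta(T_*)\le\delta_*$, then (2.4)–(2.5) has a $C^2$ solution $(w,V)$ on $Q_{T_*}$ such that*

$$
[X(w)]\le C\big(e^T+\delta(T)\big),\qquad \langle V\rangle\le C\delta(T)\qquad\text{on }Q_T,\ \text{for every }T\le T_*. \tag{2.8}
$$

*If $\rho_0$ is constant, the terms $e^{T_*}$ and $e^T$ can be omitted, and the solution is spherically symmetric.*

*Any locally Lipschitz distributional solution $(\tilde w,\tilde V)$ which satisfies, for some $C_0,p>0$,*

$$
|\tilde w|+|\nabla_{\tau,y}\tilde w|+|\tilde V|+\sigma|\nabla\tilde V|\le C_0e^{p\tau}, \tag{2.9}
$$

*coincides with $(w,V)$ for all sufficiently negative $\tau$.*

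We now return to the original variables. A continuous distributional solution $(\rho,u,\theta)$ of (1.1) on $(0,t_1)\times\mathbb R^3$, with $\rho>0$ and $\theta\ge 0$, is called a **thermal wave** if the following hold for some $C_0,p>0$.

1. One has $P=(\sigma(z)+q(\tau,z))_+$, where $q$ is Lipschitz and $|q|+|\nabla_{\tau,z}q|\le C_0\ell^p$.
2. One has $(\rho,u)=(\rho_0,0)$ where $\theta=0$. In $\{\theta>0\}$, the pair $U=(\log(\rho/\rho_0),\,u/\sqrt\theta)$ is locally Lipschitz and $|U|+P|\nabla_zU|\le C_0\ell^pP^{\alpha/2}$.

**Theorem 2.2.** *Let $n>11/6$. There are $t_*>0$ and a thermal wave on $(0,t_*)$ which attains the data (1.2) in the sense of measures and has total energy $E$ at every time. Every other thermal wave coincides with it for all sufficiently small $t$.*

*The hot region $\{\theta(t,\cdot)>0\}$ is the image of $B$ under $\eta(t,y)=\ell e^\psi y=\ell y\,(1+O(\ell))$, and the solution is classical there. The front is $\{R(t,\mathbf e)\mathbf e:|\mathbf e|=1\}$ with $R\in C^{1,1}_{\rm loc}$. Uniformly in $y\in B$ and $|\mathbf e|=1$,*

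$$
\theta(t,\eta)=\theta_c\sigma^\alpha\big(1+O(\ell)\big),\qquad \rho(t,\eta)=\rho_0(\eta)\big(1+O(\delta^2\sigma^\alpha)\big), \tag{2.10}
$$

$$
u(t,\eta)=\bar u(t,\ell y)+O\big(\ell\,\dot\ell\,\delta^2\sigma^\alpha\big), \tag{2.11}
$$

$$
R(t,\mathbf e)=\ell+\beta\,\ell^2\,\mathbf e\cdot\nabla\log\rho_0(0)+O(\ell^3),\qquad \beta=\frac{(n+2)k_1-2(n+1)}{2(5n+4)}, \tag{2.12}
$$

*where $k_1=\rho_*\kappa'(\rho_*)/\kappa_*$.*

*If $\rho_0$ is constant, the solution is spherically symmetric and exists as long as $\delta<\delta_*$, with $\delta_*$ independent of $E$. In this case*

$$
R(t)=\ell(t)\big(1+O(\delta^2)\big)=\ell(t)\big(1+O(t^{(6n-1)/(3n+2)})\big). \tag{2.13}
$$

By (2.12), the front is, up to $O(\ell^3)$, a sphere of radius $\ell$ centered at $\beta\ell^2\nabla\log\rho_0(0)$. When $\kappa'(\rho_*)\le0$, this center moves toward the thinner gas. Estimate (2.13) bounds the error made by neglecting the motion of the gas.

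## 3 Proof of Theorem 2.1

In Section 3.2 we solve the linear temperature equation with a source of the form (2.6). In Section 3.3 we solve the linear acoustic system. Neither step loses a derivative, and in Section 3.4 we combine them in a contraction argument.

### 3.1 Preliminaries

**Notations.**

1) We write $\lesssim$ for an inequality up to a constant. In this section constants depend only on $n,\gamma,k,\lambda_0$ and the exponent $\nu$ in use. They never depend on $T$.

2) For $r\ge1/4$ we use $(\tau,\sigma,y/r)$ as coordinates. With smooth coefficients $c_{ji}(y)$,

$$
N:=\sigma\partial_\sigma=-r^{-2}\sigma\,y\cdot\nabla,\qquad \partial_j=-y_j\partial_\sigma+\sum_ic_{ji}O_i,\qquad \Delta=r^2\partial_\sigma^2-3\partial_\sigma+r^{-2}\sum_iO_i^2. \tag{3.1}
$$

The fields $\bar\partial$ commute with $\partial_\sigma$, $\mathcal P$, $L_0$ and $J$. Each $[\bar\partial,\sigma\partial_j]$ is a constant combination of the $\sigma\partial_i$. The spatial fields $Z$ generate all smooth vector fields tangent to $\partial B$.

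3) We set $\|h\|_{*,\nu}=\inf\{\|(f,F)\|_{0,\nu}:h=f+\sigma\operatorname{div}F\}$.

4) We use the cutoffs $\chi_l=\chi(l\sigma)\chi(\tau+l)$, where $\chi$ is smooth, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Each $Z^I\chi_l$ is bounded uniformly in $l$.

**Lemma 3.1.** *Let $\nu\ge0$. Then*

$$
|\sigma^{a/2}Z^If|_{0,\nu}\lesssim\|f\|_{|I|+3,\nu}, \tag{3.2}
$$

$$
\|Z^If_1\,Z^{I'}f_2\|_{0,\nu}\lesssim|f_1|_{0,0}\|f_2\|_{j,\nu}+\|f_1\|_{j,0}|f_2|_{0,\nu},\qquad |I|+|I'|\le j\le5. \tag{3.3}
$$

*In particular $[f_1f_2]\lesssim[f_1][f_2]$. If $\mathcal F$ is smooth, $\mathcal F(y,0)=0$ and $[f]$ is small, then $[\mathcal F(y,f)]\lesssim[f]$.*

**Proof.** For $r\ge1/4$, take $-\log\sigma$ as the radial coordinate. By (3.1), the $Z$-derivatives are equivalent to the ordinary derivatives on the resulting four-dimensional cylinder. The measure $\sigma^{a-1}dy\,d\tau$ is comparable to $\sigma^a$ times the volume element of the cylinder. For $r\le1/2$, the $Z$-derivatives are equivalent to ordinary derivatives in $(\tau,y)$.

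Cover both regions by cells of unit size with bounded overlap. On each cell the weights are constant up to a fixed factor. Apply on each cell the embedding $H^3\subset L^\infty$ and the usual product and composition inequalities [16, 17], multiply by the weights, and sum. $\square$

**Lemma 3.2.** *In each of the norms $\|\cdot\|_{j,\nu}$ and $|\cdot|_{j,\nu}$, the functions $\psi,\nabla\psi,g,\sigma\nabla g$ are bounded by $(w,\nabla w)$. The operators $(\sigma\nabla)^jJ$ and $(\sigma\nabla)^jJ\sigma\partial_i$ are bounded for $\|\cdot\|_{0,\nu}$ and $|\cdot|_{0,\nu}$. Moreover, $\sigma|\nabla^2\psi|\lesssim\sup_B|\nabla w|$.*

**Proof.** For $|y'|\le1/2$, the map $y\mapsto y+\sigma y'$ differs from the identity by a $\frac12$-Lipschitz map and fixes $\partial B$. It satisfies

$$
\sigma(y+\sigma y')=\sigma\,\big(1-y\cdot y'-\tfrac12\sigma|y'|^2\big),
$$

and the last factor lies in $[7/16,3/2]$. So it is a diffeomorphism of $\bar B$, and composition with it is bounded in all our norms, uniformly in $y'$. The first claim now follows from

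$$
\nabla\psi=\int\phi(y')(I-y\otimes y')(\nabla w)(y+\sigma y')\,dy',
$$

$$
g=-\int\!\!\int_0^1\phi(y')\,y'\cdot(\nabla w)(y+s\sigma y')\,ds\,dy',\qquad \sigma\nabla g=\nabla w-\nabla\psi+yg .
$$

The kernel of $J$ is $\sigma^{-3}\phi((y''-y)/\sigma)$. On its support $|y''-y|\le\sigma/2$ and $\sigma(y'')$ is comparable to $\sigma$. Its derivatives of order $j$ in $(y,y'')$ are $O(\sigma^{-3-j})$. Integration by parts and Schur's test give the second claim. For the third, apply the kernel bound at a point $y_0$ to $w-w(y_0)$. $\square$

### 3.2 Weighted estimates for the temperature

**Proposition 3.3.** *Let $h$ be given by (2.6) with arbitrary functions $f,F,m_j,G$ on $Q_T$ for which*

$$
\mathcal N:=[f]+[F]+\sum_j[m_j][G]<\infty .
$$

*Then $\mathcal Pw=h$ has a solution with $[X(w)]\lesssim\mathcal N$.*

The proof consists of Lemma 3.4 and the higher-order and pointwise estimates which follow it.

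#### 3.2.1 Basic energy estimates

**Lemma 3.4.** *Let $\nu>0$ and $\|h\|_{*,\nu}<\infty$. Then $\mathcal Pw=h$ has exactly one distributional solution with $\|(w,\nabla w)\|_{0,\nu}<\infty$. It satisfies*

$$
\|(w,\nabla w)\|_{0,\nu}+\|X(w)\|_{0,\nu}\lesssim\|h\|_{*,\nu}.
$$

**Proof.** Write $\|\cdot\|=\|\cdot\|_{0,\nu}$ and $h=f+\sigma\operatorname{div}F$. Put

$$
\mathcal L_s=-\sigma\Delta+s\,y\cdot\nabla=-\sigma^{1-s}\operatorname{div}(\sigma^s\nabla\,\cdot\,),
$$

so that $\mathcal P=\alpha\partial_\tau+\mathcal L_\alpha$.

*Step 1: the case $F=0$.* By density we may assume that $f$ is a polynomial in $y$ whose coefficients are smooth in $\tau$ and vanish near $-\infty$. Since $\mathcal L_\alpha$ does not raise the degree, a system of ordinary differential equations gives a solution $w$ of the same kind.

Multiply the equation by $e^{2\nu(T-\tau)}\sigma^{\alpha-1}w$ and integrate. As $\sigma^{\alpha-1}\le\sigma^{a-1}$, we get

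$$
\int_{Q_T}e^{2\nu(T-\tau)}\big(\sigma^{\alpha-1}w^2+\sigma^\alpha|\nabla w|^2\big)\lesssim\|f\|^2. \tag{3.4}
$$

Integration by parts also gives

$$
\begin{aligned}
2\int_B\sigma^{a-1}(y\cdot\nabla w)\,\mathcal L_aw&=\int_B\sigma^{a-1}(ar^2-\sigma)|\nabla w|^2,\\
2\int_B\sigma^aw\,y\cdot\nabla w&=\int_B\sigma^{a-1}(ar^2-3\sigma)w^2 .
\end{aligned}\tag{3.5}
$$

Both weights on the right are at least $\frac a2\sigma^{a-1}-C\sigma^\alpha$.

Now write the equation as

$$
\alpha w_\tau+\mathcal L_aw+(\alpha-a)\,y\cdot\nabla w=f
$$

and multiply by $e^{2\nu(T-\tau)}\sigma^{a-1}\mathcal L_aw$. The first term gives the time-weighted integral of $\frac\alpha2\frac d{d\tau}\int_B\sigma^a|\nabla w|^2$, which is nonnegative. Since $\alpha>a$, the first identity in (3.5) and (3.4) yield $\|\mathcal L_aw\|+\|\nabla w\|\lesssim\|f\|$. The second identity and (3.4) then yield $\|w\|\lesssim\|f\|$.

*Step 2: general $F$.* We first solve

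$$
\alpha\sigma\zeta_\tau-\sigma^2\Delta\zeta+\zeta=h .
$$

Consider the space $\{\zeta:\zeta,\sigma\nabla\zeta\in L^2(\sigma^{a-1}dy)\}$, in which $C_c^\infty(B)$ is dense. When paired with the weight $\sigma^{a-1}$, the source is a bounded functional on this space, and $-\sigma^2\Delta+1$ defines a bounded bilinear form. Its quadratic form is

$$
\int_B\sigma^{a+1}|\nabla\zeta|^2+\big(\sigma^{a-1}-\tfrac12\Delta\sigma^{a+1}\big)\zeta^2 .
$$

This is coercive, because $\Delta\sigma^{a+1}\le a(a+1)\sigma^{a-1}$ and $a<1/2$. The Galerkin method [13], with pivot space $L^2(\sigma^ady)$ and zero data at $\tau=-l$, gives a solution. Letting $l\to\infty$, we obtain $\zeta$ with $\|(\zeta,\sigma\nabla\zeta)\|\lesssim\|(f,F)\|$. A direct computation shows that

$$
\mathcal P(\sigma\zeta)=h+f_1,\qquad f_1=(2+\alpha)\sigma\,y\cdot\nabla\zeta+(3\sigma-\alpha r^2-1)\zeta .
$$

Solve $\mathcal Pw_1=-f_1$ by Step 1. Then $w=\sigma\zeta+w_1$ solves $\mathcal Pw=h$, and $\|(w,\nabla w)\|\lesssim\|(f,F)\|$. The bound for $X(w)$ follows from Lemma 3.2 and

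$$
\alpha\psi_\tau=J\big(\sigma\operatorname{div}\nabla w-\alpha\,y\cdot\nabla w+h\big). \tag{3.6}
$$

*Step 3: uniqueness.* A solution with $h=0$ is smooth in the interior. Multiply by $e^{2\nu(T-\tau)}\sigma^{\alpha-1}\chi_l^2w$. The terms containing derivatives of $\chi_l$ are bounded by the integral of $e^{2\nu(T-\tau)}\sigma^{\alpha-1}(w^2+|\nabla w|^2)$ over $\{\chi_l\ne1\}$, which tends to zero. Hence (3.4) holds with $f=0$, and $w=0$. $\square$

#### 3.2.2 Higher-order energy and elliptic estimates

In the rest of Section 3.2 we take $\nu=1/2$ and omit it from the norms. By (3.3), for $|I|\le5$,

$$
\bar\partial^I(m_j\cdot\sigma\partial_jG)=\sigma\partial_j(m_j\cdot\bar\partial^IG)+f_I,\qquad \|f_I\|_0\lesssim[m_j][G].
$$

Consequently

$$
\sum_{|I|\le5}\|\bar\partial^Ih\|_*+\|h\|_4+|h|_0\lesssim\mathcal N. \tag{3.7}
$$

For one derivative the same identity gives

$$
\bar\partial h=f'+\sigma\operatorname{div}F',\qquad |f'|_0+|F'|_0+\|F'\|_4\lesssim\mathcal N. \tag{3.8}
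$$

Let $w$ be the solution from Lemma 3.4. By uniqueness, the solution operator commutes with rotations and with the shifts $f(\tau)\mapsto f(\tau-s)$, $s>0$. Difference quotients and (3.7) therefore give

$$
\|\bar\partial^Iw\|_0+\|\nabla\bar\partial^Iw\|_0\lesssim\mathcal N,\qquad |I|\le5. \tag{3.9}
$$

Put $\|f\|_{(j)}=\sum_{i\le j}\|\sigma^i\nabla^if\|_0$. Apply the interior estimate for $\Delta$ to $f$ minus its mean on balls of radius comparable to $\sigma$, and sum. This gives

$$
\|\nabla f\|_{(j+1)}\lesssim\|\sigma\Delta f\|_{(j)}+\|\nabla f\|_0 . \tag{3.10}
$$

We claim that $\|\nabla\bar\partial^Iw\|_{(j)}\lesssim\mathcal N$ whenever $|I|+j\le5$. For $j=0$ this is (3.9). Suppose it holds for some $j$, and let $|I|+j\le4$. In

$$
\sigma\Delta\bar\partial^Iw=\alpha\bar\partial^Iw_\tau+\alpha\,y\cdot\nabla\bar\partial^Iw-\bar\partial^Ih,
$$

each term on the right has norm $\|\cdot\|_{(j)}\lesssim\mathcal N$, by the induction hypothesis, (3.9) and (3.7). So (3.10) proves the claim for $j+1$. Thus

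$$
\|(w,\nabla w)\|_5\lesssim\mathcal N. \tag{3.11}
$$

#### 3.2.3 Pointwise estimates

Call a function *bounded* if it is $O(\mathcal Ne^{-(T-\tau)/2})$. By (3.2) and (3.11), $\sigma^{a/2}Z^I(w,\nabla w)$ is bounded for $|I|\le2$. It remains to remove the factor $\sigma^{a/2}$ for $|I|\le1$ in the region $r\ge1/2$.

Since $\sigma^{-a/2}$ is integrable, integration in $\sigma$ shows that $\bar\partial^Iw$ is bounded for $|I|\le2$. By (3.1), the equation reads

$$
(N+\alpha)\partial_\sigma w=r^{-2}\Big(\alpha w_\tau+3\sigma\partial_\sigma w-\sigma r^{-2}\sum_iO_i^2w-h\Big), \tag{3.12}
$$

and the right side is bounded. We use the following formula, valid if $c>0$ and $\sigma^c\varphi\to0$ as $\sigma\to0$:

$$
\varphi(\sigma)=\sigma^{-c}\int_0^\sigma s^{c-1}\big((N+c)\varphi\big)(s)\,ds. \tag{3.13}
$$

As $\alpha>a/2$, it applies to $\partial_\sigma w$ with $c=\alpha$. Hence $\partial_\sigma w$ and $N\partial_\sigma w$ are bounded.

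Next apply $\bar\partial$ to (3.12). By (3.1), (3.2) and (3.8), $\sigma\operatorname{div}F'+N(y\cdot F')$ is bounded. The terms $\bar\partial w_\tau$, $\sigma\bar\partial\partial_\sigma w$ and $\sigma\bar\partial O_i^2w$ are bounded by what was shown above. Therefore

$$
(N+\alpha)\big(\bar\partial\partial_\sigma w-r^{-2}y\cdot F'\big)
$$

is bounded. By (3.13), so is $\bar\partial\partial_\sigma w$. In view of (3.1) and (3.11), we have proved $[w]+[\nabla w]\lesssim\mathcal N$.

Lemma 3.2 now controls every component of $X(w)$ except $\psi_\tau$. For this component apply $(\sigma\nabla)^j\bar\partial^I$ to (3.6), commute $\bar\partial^I$ with $J$, and use Lemma 3.2, (3.7) and (3.8). This proves Proposition 3.3. $\square$

### 3.3 Weighted energy estimates for the density and velocity

Here $L=L_0+\Pi$ has given coefficients. We assume that $SA_1,SA_2,SA_3$ are symmetric and that

$$
[\vartheta-1]+\sum_{j=0}^3[A_j]\le\epsilon. \tag{3.14}
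$$

**Proposition 3.5.** *If $\epsilon$ is small and $\|H\|_{5,\mu}+|H|_{0,\mu}<\infty$, then $LV=H$ has a unique solution with $\langle V\rangle<\infty$, and*

$$
\langle V\rangle\lesssim\|H\|_{5,\mu}+|H|_{0,\mu}.
$$

#### 3.3.1 Basic energy estimates

**Lemma 3.6.** *Let $\nu>j\ge0$, and let $\epsilon$ be small depending on $\nu$ and $j$. If $V\in H^1_{\rm loc}((-\infty,T]\times B)$ and $\|V\|_{0,\nu}<\infty$, then*

$$
\|V\|_{0,\nu}\lesssim\|(L-j\sigma)V\|_{0,\nu}.
$$

**Proof.** Suppose first that $V$ vanishes near $\partial B$ and near $\tau=-\infty$. Multiply $(L-j\sigma)V$ by $e^{2\nu(T-\tau)}\sigma^{a-1}SV$ and integrate by parts. The term at $\tau=T$ is nonnegative.

Since $\operatorname{div}(\sigma^ay)=\sigma^{a-1}(3\sigma-ar^2)$, the remaining integrand is the weight times the quadratic form of the matrix

$$
\big((\nu-j+\tfrac32)\sigma-\tfrac a2r^2\big)I+K+O(\epsilon).
$$

Derivatives of $S$ and $SA_i$ occur here only with a factor $\sigma$, so (3.14) controls them. The form is at least $\big((\nu-j)\sigma+\frac a2r^2-C\epsilon\big)|V|^2$. It is uniformly positive because $2\sigma+r^2=1$.

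In general apply this to $\chi_lV$. The commutator $[L,\chi_l]$ is a uniformly bounded matrix which tends to zero pointwise, so we can let $l\to\infty$. $\square$

#### 3.3.2 Higher-order energy estimates

**Proof of Proposition 3.5.** Uniqueness follows from Lemma 3.6.

For existence, assume first that $\vartheta-1$, $A_j$ and $H$ are smooth and vanish for $r\ge r_0$ and for $\tau\le\tau_0$, where $r_0<1$. After division by $\sigma$, the system is symmetric hyperbolic. For $r\ge r_0$ it is a homogeneous transport equation directed inward. So the Cauchy problem with zero data at $\tau_0$ has a smooth solution which vanishes for $r\ge r_0$. In particular $\langle V\rangle<\infty$.

Put $\mathcal R=\|H\|_{5,\mu}+|H|_{0,\mu}+\epsilon\langle V\rangle$. We apply (3.3) at order four to the pairs $(A_j,\sigma\partial_jV)$ and $(ZA_j,\sigma\partial_jV)$, and at order five to $(A_0,V)$. This gives

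$$
\|\Pi V\|_{4,\mu}+|\Pi V|_{0,\mu}+\sum_{|I|\le5}\|[Z^I,\Pi]V\|_{0,\mu}\lesssim\epsilon\langle V\rangle. \tag{3.15}
$$

*Step 1 (tangential derivatives).* Since $\bar\partial$ commutes with $L_0$, Lemma 3.6 and (3.15) give $\|\bar\partial^IV\|_{0,\mu}\lesssim\mathcal R$ for $|I|\le5$.

*Step 2 (away from the center).* Write the equation as

$$
\sigma\,y\cdot\nabla V=\sigma V_\tau+KV+\Pi V-H .
$$

Apply $(\sigma y\cdot\nabla)^j\bar\partial^I$ with $j+|I|\le4$. Induction on $j$, starting from Step 1, gives $\|(\sigma y\cdot\nabla)^j\bar\partial^IV\|_{0,\mu}\lesssim\mathcal R$ for $j+|I|\le5$. By (3.1), the part of $\|V\|_{5,\mu}$ coming from $r\ge1/4$ is $O(\mathcal R)$.

*Step 3 (near the center).* Let $\chi^o(y)$ be a smooth cutoff equal to one for $r\le1/4$ and to zero for $r\ge1/2$. Let $D$ be a product of $i$ derivatives $\partial_\tau$ and $j$ ordinary $y$-derivatives, with $i+j\le5$. Then $[D,y\cdot\nabla]=jD$.

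Apply $\sigma\chi^oD\sigma^{-1}$ to $LV=H$. We find that $(L-j\sigma)(\chi^oDV)$ is a sum of three kinds of terms:

- derivatives of $H$, and commutators with $\Pi$ as in (3.15);
- derivatives of $V$ of order $i+j$, supported in $1/4\le r\le1/2$;
- derivatives of $V$ of order less than $i+j$, supported in $r\le1/2$.

The first two kinds have norm $O(\mathcal R)$. Since $\mu>5\ge j$, Lemma 3.6 applies. Induction on $i+j$ gives $\|V\|_{5,\mu}\lesssim\mathcal R$.

*Step 4 (pointwise bounds).* For $r\le1/2$ we use (3.2). For $r\ge1/2$,

$$
\big(N+\operatorname{diag}(a,\alpha I_3)\big)V=r^{-2}\big(H-\Pi V-\sigma V_\tau+(0,\tfrac32\sigma V')\big).
$$

The right side is $O(\mathcal Re^{-\mu(T-\tau)})$ by (3.2), (3.15) and Step 3. By (3.13) the same bound holds for $V$, and hence for $NV$. By (3.2) it holds for $\sigma O_iV$. Thus $\langle V\rangle\lesssim\mathcal R$, and the term $\epsilon\langle V\rangle$ can be absorbed.

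For general data, multiply $\vartheta-1$, $SA_j$ and $H$ by $\chi_l$. Then mollify them on a sufficiently small scale, with a kernel that is one-sided in $\tau$. This preserves the symmetry condition, and preserves the bounds up to a fixed factor. The approximate coefficients converge locally uniformly, so a weak limit of the corresponding solutions solves $LV=H$ and satisfies the estimate. $\square$

### 3.4 Nonlinear estimates and the iteration

Let $\epsilon>0$ be small, and take $T$ with $e^T+\delta(T)\le\epsilon^2$. Define

$$
\mathcal S_T=\{(w,V):[X(w)]\le\epsilon,\ \langle V\rangle\le\epsilon\}.
$$

A hat will denote a difference, for example $\hat X=\tilde X-X$.

**Lemma 3.7.** *Let $(w,V)\in\mathcal S_T$, and let $(\tilde w,\tilde V)$ satisfy*

$$
|\tilde X|+\sigma|\nabla^2\tilde\psi|+|\tilde V|+\sigma|\nabla\tilde V|\lesssim\epsilon. \tag{3.16}
$$

*Then*

$$
|\hat A_j|\lesssim|\hat X|+|\hat V|,\qquad |\hat H|\lesssim\epsilon|\hat X|,\qquad |\hat Y|\lesssim\epsilon|\hat X|+|\hat V|,
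$$

$$
\|\hat h\|_{*,\nu}\lesssim\epsilon\|\hat X\|_{0,\nu}+\|\hat Y\|_{0,\nu}. \tag{3.17}
$$

**Proof.** The pointwise bounds follow from the mean value theorem. By (2.7), so does $|\hat f|+|\hat F|\lesssim\epsilon|\hat X|+|\hat Y|$. For the last term in (2.6), write

$$
\tilde m_j\cdot\sigma\partial_j\tilde G-m_j\cdot\sigma\partial_jG=\hat m_j\cdot\sigma\partial_jG+\sigma\partial_j(\tilde m_j\cdot\hat G)-(\sigma\partial_j\tilde m_j)\cdot\hat G .
$$

Here $|\sigma\partial_jG|\lesssim\epsilon$ since $(w,V)\in\mathcal S_T$. Also $|\tilde m_j|+|\sigma\partial_j\tilde m_j|\lesssim\epsilon$ by (2.7) and (3.16). This proves (3.17). $\square$

**Existence.** Let $(w,V)\in\mathcal S_T$. By (3.2), $[\sigma^aV]\lesssim\langle V\rangle$. Moreover $[e^\tau]\lesssim e^T$ and $[\delta\sigma^a]\lesssim\delta(T)$. Lemma 3.1 therefore gives (3.14), with $C\epsilon$ in place of $\epsilon$, and

$$
[Y]\lesssim e^T+\langle V\rangle,\qquad \|H\|_{5,\mu}+|H|_{0,\mu}\lesssim\delta(T).
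$$

The last bound uses $\mu<\omega$.

Define $V^\sharp$ by $LV^\sharp=H$, with $L$ and $H$ computed from $(w,V)$. Then define $w^\sharp$ by $\mathcal Pw^\sharp=h$, with $h$ computed from $(w,V^\sharp)$. Propositions 3.5 and 3.3, together with (2.7), give

$$
\langle V^\sharp\rangle\lesssim\delta(T),\qquad [X(w^\sharp)]\lesssim[X(w)]^2+e^T+\delta(T). \tag{3.18}
$$

Both right sides are $O(\epsilon^2)$. So $(w,V)\mapsto(w^\sharp,V^\sharp)$ maps $\mathcal S_T$ into itself.

Give $\mathcal S_T$ the distance $d=\|\hat X\|_{0,\nu}+\|\hat V\|_{0,\nu}$ with $\nu=1/2$. It is complete, by weak lower semicontinuity of the higher norms, and its elements satisfy (3.16). For two elements,

$$
L\hat V^\sharp=\hat H-\sum_{j=1}^3\hat A_j\,\sigma\partial_j\tilde V^\sharp-\hat A_0\tilde V^\sharp,\qquad \mathcal P\hat w^\sharp=\hat h .
$$

Lemmas 3.4, 3.6 and 3.7 yield

$$
\|\hat V^\sharp\|_{0,\nu}\lesssim\epsilon d,\qquad \|\hat X^\sharp\|_{0,\nu}\lesssim\epsilon\|\hat X\|_{0,\nu}+\|\hat V^\sharp\|_{0,\nu}\lesssim\epsilon d. \tag{3.19}
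$$

Thus the map is a contraction for a fixed small $\epsilon$. We take $\delta_*=\epsilon^2$ and $T=T_*$. The fixed point solves (2.4)–(2.5), and $X,V\in H^5_{\rm loc}\subset C^2$.

For $T<T_*$, the restriction of this solution lies in $\mathcal S_T$. By uniqueness for the linear problems it is a fixed point there. So (3.18) gives (2.8).

If $\rho_0$ is constant, then $\lambda_0=\Lambda=0$ and $e^T$ never occurs. The iteration starting from $(0,0)$ then preserves spherical symmetry.

**Uniqueness.** Let $(\tilde w,\tilde V)$ satisfy (2.9). Choose $0<\nu<\min\{p,1/2\}$, and then $\epsilon$ small for this $\nu$. For sufficiently negative $T$, our solution lies in $\mathcal S_T$ by (2.8). By Lemma 3.2, the left side of (3.16) is $O(e^{p\tau})$. Hence (3.16) holds on $Q_T$ for sufficiently negative $T$, and $d<\infty$.

The proof of (3.19) uses only these bounds on the second pair, so it applies to the two solutions. It gives $d\lesssim\epsilon d$, and hence $d=0$. This completes the proof of Theorem 2.1. $\square$

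## 4 Proof of Theorem 2.2

Constants may now depend also on $E$. Since $\omega>5$, estimate (2.8) gives

$$
|X|+|ZX|\lesssim\ell,\qquad |V|+\sigma|\nabla V|\lesssim\delta\lesssim\ell^5. \tag{4.1}
$$

**Step 1 (existence).** The map $\Phi(\tau,\cdot)$ preserves rays and is close to the identity in the Lipschitz norm. So it is a bi-Lipschitz map of $\bar B$ onto a star-shaped set, and $R=\ell e^{\psi(\tau,\mathbf e)}$. The derivatives $\bar\partial^I\psi$, $|I|\le2$, are bounded by (4.1). Hence $R\in C^{1,1}_{\rm loc}$.

Define $(\rho,u,\theta)$ by (2.2)–(2.3) inside the front and as $(\rho_0,0,0)$ outside. This is a classical solution of (1.1) on each side. The first formula in (2.10) follows from (4.1).

The functions $\rho-\rho_0$, $u$, $\theta$ and $\theta^n\nabla\theta=\alpha\theta\nabla\theta^n$ are continuous and vanish on the front. Thus the conserved densities and their fluxes have no jump across this Lipschitz hypersurface. It follows that (1.1) holds in distributions and that the total energy is constant.

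As $t\to0$, we have $\rho\to\rho_0$ uniformly and $|u|\lesssim\dot\ell\delta^2\lesssim\ell^{3n-2}\to0$. The hot region shrinks to the origin, and $\int\rho\theta\,dx\to E$ by (1.4). This proves (1.2) and shows that the energy equals $E$.

In the hot region, $q=P-\sigma(z)$ satisfies

$$
q(\tau,\Phi)=\tfrac12(e^{2\psi}-1)+e^{2\psi}\sigma g. \tag{4.2}
$$

Extend $q$ outside as a constant along each ray. Then (4.1) gives condition 1 in the definition of a thermal wave, with $p=1$. Condition 2 follows from (4.1) and

$$
U=\sigma^a\big(V_0,\ \sqrt{(\gamma-1)/\vartheta}\;V'\big). \tag{4.3}
$$

**Step 2 (density and velocity).** By (2.1), (2.3) and (4.1),

$$
|\mathcal D(\sigma^aV_0)|=|\operatorname{div}_zv+v\cdot\Lambda|\lesssim\delta^2\sigma^{\alpha-1}.
$$

On the other hand, since $b+y$ is small,

$$
\mathcal D(\delta^2\sigma^\alpha)=\delta^2\sigma^{\alpha-1}(2\omega\sigma-\alpha\,b\cdot y)\gtrsim\delta^2\sigma^{\alpha-1}.
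$$

A backward integral curve of $\mathcal D$ either approaches $\partial B$ or continues to $\tau=-\infty$. In both cases $\sigma^aV_0$ and $\delta^2\sigma^\alpha$ tend to zero. Hence $|\sigma^aV_0|\lesssim\delta^2\sigma^\alpha$, which completes (2.10).

A change of variable in (1.5) gives $\bar u(t,\ell y)=\dot\ell\delta^2\bar v(y)$, where

$$
\bar v(y)=\alpha y\int_1^{1/r}\sigma(sy)^{\alpha-1}s^{2-3n}ds .
$$

This function satisfies $|\bar v|\lesssim\sigma^\alpha$ and $(3n-2)\bar v-y\cdot\nabla\bar v=\alpha\sigma^{\alpha-1}y$. By (2.4) and (4.1), the bounded function $W=V/\delta-(0,\sigma^{-\alpha}\bar v)$ therefore solves

$$
\sigma(\partial_\tau-y\cdot\nabla)W+(K+\omega\sigma)W=O(e^\tau).
$$

The diagonal matrix $K+\omega\sigma$ is uniformly positive, and $\int d\tau/\sigma$ diverges along every maximal backward characteristic. Integration along these characteristics gives $|W|\lesssim e^\tau$, which is (2.11).

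**Step 3 (the front).** Put $\lambda_1=e^\tau y\cdot\nabla\lambda_0(0)$. By (2.8), $[X]\lesssim e^T$ and $[\lambda-\lambda_1]+[v]\lesssim e^{2T}$. Taylor's formula and (2.7) give $h=h_1+h_2$. Here $h_2$ has the form (2.6) with $\mathcal N\lesssim e^{2T}$. The term $h_1$ is the first variation in $\lambda$ of the right side of the third equation of (2.1) at $P=\sigma$:

$$
h_1=\lambda_1\big((k_1-1)(\alpha-(3+2\alpha)\sigma)-k_1\sigma\big).
$$

For constants $\beta,\beta'$ one computes

$$
\mathcal P\big(\lambda_1(\beta+\beta'\sigma)\big)=\lambda_1\big(\alpha(2\beta-\beta')+(5+4\alpha)\beta'\sigma\big).
$$

This equals $h_1$ when $2\beta-\beta'=k_1-1$ and $(5+4\alpha)\beta'=-(k_1-1)(3+2\alpha)-k_1$. These equations give the value of $\beta$ in (2.12). By Proposition 3.3 and the uniqueness in Lemma 3.4,

$$
w=\lambda_1(\beta+\beta'\sigma)+O(e^{2\tau}).
$$

Since $\psi=w$ on $\partial B$, (2.12) follows.

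Now let $\rho_0$ be constant. Then $|Y|\lesssim\delta^2$ by Step 2 and (4.1), and $h$ vanishes at $(w,V)=(0,0)$. Comparing with this pair in (3.17) and using Lemma 3.4, we get $\|X\|_{0,1/2}\lesssim\delta(T)^2$.

The function $\psi$ depends only on $(\tau,r)$. For $j\ge2$, let $\psi_j$ be its mean over the rectangle

$$
D_j=\{T-2^{-j}<\tau<T,\ \ 2^{-j-1}<1-r<2^{-j+1}\}.
$$

Then $|\psi_2|\lesssim\delta(T)^2$. The two-dimensional Poincaré inequality gives

$$
|\psi_{j+1}-\psi_j|\lesssim\|\nabla_{\tau,r}\psi\|_{L^2(D_j\cup D_{j+1})}\lesssim2^{-j(1-a)/2}\delta(T)^2 .
$$

Summing over $j$, we obtain $|\psi|\lesssim\delta(T)^2$ at $\tau=T$, $r=1$. This proves (2.13).

**Step 4 (uniqueness).** Consider any thermal wave, with its function $q$. We show that it can be written in the form (2.2)–(2.3). Set

$$
\Xi(\tau,y,s)=s+e^{-2s}\big(\tfrac12+q(\tau,e^sy)\big)-\tfrac12 .
$$

For $|s|\le1$ we have $|\Xi|\lesssim s^2+C_0e^{p\tau}$. The local Lipschitz constant of $\Xi$ is $O(C_0e^{p\tau})$ in $(\tau,y)$ and $O(|s|+C_0e^{p\tau})$ in $s$. The operator $J$ does not increase supremum norms and is bounded on Lipschitz functions.

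Take $C_1$ large and then $T$ sufficiently negative. The map $\psi\mapsto J\,\Xi(\cdot,\psi)$ preserves the set $\{|\psi|+|\nabla_{\tau,y}\psi|\le C_1e^{p\tau}\text{ on }Q_T\}$ and is a contraction on it in the supremum norm. Let $\tilde\psi$ be the fixed point, and put

$$
\tilde w=\Xi(\cdot,\tilde\psi),\qquad \tilde g=(\tilde w-\tilde\psi)/\sigma .
$$

Then $\tilde\psi=J\tilde w$, and $\tilde w$ satisfies the bound in (2.9). By Lemma 3.2, $|X(\tilde w)|\lesssim e^{p\tau}$. The definition of $\Xi$ gives

$$
\sigma(e^{\tilde\psi}y)+q(\tau,e^{\tilde\psi}y)=e^{2\tilde\psi}\sigma(y)(1+\tilde g).
$$

The right side is positive in $B$ and zero on $\partial B$. Moreover, $\sigma(z)+q$ decreases strictly along rays for $|z|\ge1/2$. So the hot region is exactly the image of $B$, and (2.2) holds.

Define $\tilde V$ by (2.3). Condition 2 and (4.3) give the rest of (2.9). In the hot region the solution is locally Lipschitz. Thus the first two equations of (2.1) hold almost everywhere, and the third holds in distributions. The passage to (2.4)–(2.5) remains valid, because the change of variables is bi-Lipschitz and smooth in $y$, and every factor multiplying a distributional derivative is locally Lipschitz in the corresponding variable.

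By Theorem 2.1, $(\tilde w,\tilde V)=(w,V)$ for sufficiently negative $\tau$. This completes the proof of Theorem 2.2. $\square$

## 5 Appendix

**Proof of (2.5)–(2.7).** By (2.2), $\nabla_zP=e^{2\psi}M\xi$, where

$$
\xi=(1+g)(2\sigma\nabla\psi-y)+\sigma\nabla g .
$$

Divide the third equation of (2.1) by $e^{2\psi}$, and put $G'=ke^{2\psi}M\xi+y$. The result is

$$
\alpha\sigma g_\tau=f_0+\sigma\operatorname{div}F_0+\sum_jm_j\cdot\sigma\partial_jG. \tag{5.1}
$$

Here, with $e_j$ the standard basis of $\mathbb R^3$,

$$
\begin{aligned}
G&=(G',v),\qquad F_0=G'-(\gamma-1)v,\\
m_j&=\Big(\big(e^{-\lambda}(1+g)M-I\big)e_j,\ \ -(\gamma-1)\big((1+g)M-I\big)e_j\Big),\\
f_0&=e^{-\lambda}\big(\alpha ke^{2\psi}|M\xi|^2-\sigma(1+g)\operatorname{tr}M\big)+\sigma(1+g)(3-2\alpha\psi_\tau)-\alpha\,b\cdot\xi .
\end{aligned}
$$

At $(X,Y)=0$ we have $M=I$, $k=1$ and $\xi=b=-y$, so all these functions vanish there. The stated dependence of $m_j$ can be read off from its formula.

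Let $f_0^{\rm lin}$ and $F_0^{\rm lin}$ be the parts of $f_0$ and $F_0$ linear in $X$ at $Y=0$. By (4.2), the first variation of $P$ at fixed $z$ is $\psi+\sigma g=w$. For $Y=0$ the third equation of (2.1) is

$$
\alpha(P_\tau-z\cdot\nabla_zP)-3P-P\Delta_zP-\alpha|\nabla_zP|^2=0,
$$

with $P_\tau$ taken at fixed $z$. It is solved exactly by $P=\sigma(z)$, and its linearization there is $\mathcal P$. Hence

$$
\alpha\sigma g_\tau-f_0^{\rm lin}-\sigma\operatorname{div}F_0^{\rm lin}=\mathcal Pw .
$$

Setting $f=f_0-f_0^{\rm lin}$ and $F=F_0-F_0^{\rm lin}$ in (5.1) proves (2.5)–(2.7). $\square$
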